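\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\Zm}{\mathbb Z}
\newcommand{\Qm}{\mathbb Q}
\newcommand{\Fm}{\mathbb F}
\newcommand{\Am}{\mathbb A}
\newcommand{\Vm}{\mathbb V}
\newcommand{\BC}{\mathcal B}
\newcommand{\HC}{\mathcal H}
\newcommand{\KC}{\mathcal K}
\newcommand{\MC}{\mathcal M}
\newcommand{\SC}{\mathcal S}
\newcommand{\TC}{\mathcal T}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\hh}{\mathsf h}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HH}{HH}
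\DeclareMathOperator{\KR}{KR}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rem}{\smallskip\noindent\textit{Remark. }}

\title[Deligne--Lusztig varieties and link homology]
{Deligne--Lusztig cohomology computes Khovanov--Rozansky homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y_\beta$ be the Deligne--Lusztig variety of $GL_n(\Fm_q)$ attached to a
positive braid $\beta$, and let $l$ be a prime dividing $q-1$. We prove that
the $l$-adic cohomology complex of $Y_\beta$, paired with a lattice independent
of $\beta$, is a deformed $\mathfrak{sl}_N$ Khovanov--Rozansky complex of the
closure of $\beta$. Modulo $l$, this realizes the $\mathfrak{sl}_N$ homology of
the link as the \'etale cohomology of a local system on an affine space. For
$l>n$ it determines the part of $H^*_c(Y_\beta,\Zm_l)$ seen by the trivial
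module, torsion included. This part has torsion for every $d$-th root of the
full twist with $d<n-1$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The alternating sum of the $\overline\Qm_l$-cohomology groups of a
Deligne--Lusztig variety has been understood since \cite{DL}. Some information
on the individual groups is available for every variety attached to a positive
braid. For instance the trivial representation occurs only in top degree,
cf.\ \cite{DMR}.

Modular representation theory requires $\Zm_l$-coefficients. Here the
description of the individual groups, and of their torsion, is an open problem
outside a few families; see \cite{Du3} for a survey. Torsion-freeness results
were obtained by Dudas \cite{Du1} for Coxeter varieties and by Ghazizadeh
\cite{Gh} for certain parabolic varieties of $GL_n$. Dudas also observed that
torsion occurs for a root of the full twist in type $F_4$,
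cf.\ \cite[Remark 3.1]{Du2}. For roots of the full twist, Eteve \cite{Et3} has
recently proved the vanishing of the higher self-extensions of the cohomology
complex, but this does not compute its cohomology groups.

In this paper we solve the problem, for $GL_n$, for all positive braids and for
all primes $l>n$ dividing $q-1$, on the part of the cohomology seen by the
trivial module. The answer is the link homology of Khovanov and Rozansky
\cite{KR}. A version for complexes holds for every $l$ dividing $q-1$.

Let $n\geq2$ and $\Gamma=GL_n(\Fm_q)$. Let $F$ be the Frobenius endomorphism of
$GL_n$ over $\overline\Fm_q$, let $\bT$ be the diagonal torus and let $\bU$ be
the upper unitriangular group. Let $\dot s_i$ be the image of
$\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ in the $i$-th root
$SL_2$. To a positive braid word $\beta=\sigma_{i_1}\cdots\sigma_{i_m}$ is
attached the smooth $m$-dimensional $\Gamma$-variety
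\[
Y_\beta=\{(g_0\bU,\dots,g_m\bU):\ g_{j-1}^{-1}g_j\in\bU\dot s_{i_j}\bU,\quad
g_m\bU=F(g_0)\bU\}.
\]
Let $l^\nu>1$ be the largest power of $l$ dividing $q-1$. Choose a set
$\Sigma\subset\mu_{l^\nu}(\overline\Qm_l)$ of cardinality $N\geq1$ and put
\[
\Lambda=\Zm_l[\Sigma],\qquad f(x)=\prod_{\zeta\in\Sigma}(x-\zeta).
\]
We write $K$, $k$, $\varpi$ for the fraction field, the residue field and a
uniformizer of $\Lambda$. \emph{We assume that $f$ has a primitive in
$\Lambda[x]$.} This holds if $N<l-1$, and also if $\Sigma=\mu_N$ with $N>1$.
Let $\KR_f(\beta)$ be the Khovanov--Rozansky complex of the closure of $\beta$
whose potential is this primitive, cf.\ Definition \ref{def-KR}. It is a
complex of finite free $\Lambda$-modules in homological degrees $0,\dots,m$.
Over $k$ it computes the undeformed $\mathfrak{sl}_N$ homology. Over $K$, for
$f=x^N-1$, it is the deformation of Lee and Gornik \cite{Lee,Go}.

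Fix a generator $\gamma$ of the Sylow $l$-subgroup of $\Fm_q^\times$. Let
$\chi_\zeta$ be the character of $\Fm_q^\times$ of $l$-power order which sends
$\gamma$ to $\zeta$. Consider an $\mathfrak S_n$-orbit $O\subset\Sigma^n$ in
whose elements $\zeta$ occurs $n_\zeta$ times. We denote by $\rho_O$ the
irreducible representation of $\Gamma$ over $K$ parabolically induced from the
character $\boxtimes_\zeta\,\chi_\zeta\circ\det$ of
$\prod_\zeta GL_{n_\zeta}(\Fm_q)$. We regard it as a right module.

\begin{thmA}
There is a $\Gamma$-stable lattice $M\subset\bigoplus_O\rho_O$ such that, for
every positive braid word $\beta$ of length $m$,
\[
M\otimes^L_{\Lambda\Gamma}R\Gamma_c(Y_\beta,\Lambda)[2m]\simeq\KR_f(\beta).
\]
If $l>n$ and $\Sigma=\mu_{l^\nu}$, then $M=\varepsilon\Lambda\Gamma$ is the
projective cover of the trivial module, $\varepsilon$ being a primitive
idempotent, and for all $j$
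\[
\varepsilon H_c^{2m-j}(Y_\beta,\Lambda)\simeq H_j(\KR_f(\beta)).
\]
\end{thmA}

Let $\MC$ be the local system on $GL_n$ attached to $M$ by the Lang covering
$g\mapsto g^{-1}F(g)$. Let $u_i(z)$ be the $i$-th simple root subgroup and put
\[
\mathrm{br}_\beta:\Am^m\times\bU\longrightarrow GL_n,\qquad
(z,u)\mapsto u_{i_1}(z_1)\dot s_{i_1}\cdots u_{i_m}(z_m)\dot s_{i_m}u .
\]

\begin{corB}
With $\delta=m+\dim\bU$, the group
$H_c^{2\delta-j}(\Am^m\times\bU,\mathrm{br}_\beta^*\MC\otimes k)$ is the
$\mathfrak{sl}_N$ homology over $k$, in homological degree $j$, of the closure
of $\beta$.
\end{corB}

Every $N$ is obtained for suitable $l$ and $q$. For $q=3$, $l=2$ and
$\Sigma=\{\pm1\}$ we get the $\mathfrak{sl}_2$ theory, that is Khovanov
homology, over $\Fm_2$. Theorem \ref{thm-all} extends Theorem A to braids with
negative crossings, hence to all links. We recover the homological grading
only, and make no claim about the quantum grading.

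\begin{thmC}
Suppose that $l>n$ and put $N=l^\nu$, $\Sigma=\mu_N$.
\begin{enumerate}
\item Suppose that the closure of $\beta$ has $c$ components and that its
$\mathfrak{sl}_N$ homology over $k$ has total dimension $b$. Then the torsion
of $\varepsilon H^*_c(Y_\beta,\Lambda)$ is a sum of exactly $(b-N^c)/2$ nonzero
cyclic $\Lambda$-modules.
\item If $\beta^d$ is the full twist and $d<n-1$, then the torsion submodule of
$H_c^{2m-2}(Y_\beta,\Zm_l)$ has a trivial composition factor.
\end{enumerate}
\end{thmC}

The case $d=1$ is the variety of the full twist, which occurs in the geometric
form of Brou\'e's conjecture for these primes.

Note that Webster and Williamson \cite{WW} constructed the triply graded
homology from weight filtrations on equivariant cohomology. Kitchloo \cite{Ki}
and Mejia-Gomez \cite{Me} approach $\mathfrak{sl}_N$ homology through twisted
equivariant cohomology of the Bott--Samelson spaces of a cube of resolutions.
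Corollary B involves neither a filtration nor a cube.

\rem The condition $\Sigma\subset\mu_{l^\nu}$ plays two roles.
\begin{itemize}
\item The roots of $f$ are congruent to $1$. So the Khovanov--Rozansky
construction makes sense on sheaves with unipotent monodromy.
\item The roots of $f$ are fixed by $x\mapsto x^q$, which is how Frobenius acts
on monodromy. So the construction is invariant under Frobenius, although its
potential is not.
\end{itemize}

The argument has four parts.

(1) The Khovanov--Rozansky construction is a trace $\KC$ on Soergel bimodules.
We show that it is also a trace twisted by Frobenius,
cf.\ Proposition \ref{prop-twist}.

(2) We show that, among twisted traces with free values, $\KC$ is determined by
its ranks and by its value on the unit object, cf.\ Corollary \ref{cor-rigid}.
Twisted traces were brought into link homology by Beliakova, Putyra and Wehrli
\cite{BPW}. The idea of recovering the theory from the trivial braid comes from
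the annular evaluation of Queffelec, Rose and Sartori \cite{QRS}, and our
criterion is close to the universal construction used in \cite{RW}.

(3) By the work of Eteve \cite{Et1,Et2} and Zhu \cite{Zhu}, Deligne--Lusztig
theory gives a twisted trace with values in projective
$\Lambda\Gamma$-modules. We choose $M$ so that pairing with $M$ gives the right
value on the unit object. Theorem A follows.

(4) The torsion classes of Theorem C(2) are detected by $H_3(\Gamma,\Zm_l)$,
cf.\ \S\ref{para-torsion}.

\section{Recollections on Soergel bimodules and Hecke categories}

\subsection{Soergel bimodules}

Put $W=\mathfrak S_n$, $R_0=\Lambda[x_1,\dots,x_n]$ and
$R=\Lambda[[x_1-1,\dots,x_n-1]]$. Let $s_i$ be the simple transpositions and
$\partial_i(a)=(a-s_ia)/(x_i-x_{i+1})$. A subset $J\subset\{1,\dots,n-1\}$
defines a Young subgroup $W_J=\prod_j\mathfrak S_{n_j}$, with ring of
invariants $R^J$.

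\begin{nota}
Put $B_J=R\otimes_{R^J}R$ and $B_i=B_{\{i\}}$. Tensor products over $R$ are
written by juxtaposition. Let $\BC$ be the category of finite direct sums of
bimodules $B_{J_1}\cdots B_{J_t}$, and let $\SC$ be its idempotent completion.
For each $w\in W$ fix a reduced word, and let $B_{\underline w}$ be the
corresponding product of the $B_i$.
\end{nota}

We define $\BC_0$ in the same way over $R_0$. The objects and morphism spaces
of $\BC$ are obtained from those of $\BC_0$ by the flat base change
$R_0^W\to R^W$. Consider the bimodule maps
\begin{align*}
\mu_i&:B_i\to R,& a\otimes b&\mapsto ab,\\
\eta_i&:R\to B_i,& 1&\mapsto x_i\otimes1-1\otimes x_{i+1},\\
\iota_i&:B_i\to B_iB_i,& a\otimes b&\mapsto a\otimes1\otimes b,\\
\pi_i&:B_iB_i\to B_i,& a\otimes c\otimes b&\mapsto a\,\partial_i(c)\otimes b.
\end{align*}
The category $\BC$ is rigid, and $B_i$ is self-dual with evaluation
$\mu_i\pi_i$. We use the following standard facts. See \cite{El} for (S1). The
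statement (S2) is the double leaves theorem of \cite{Li,EW}, proved for
bimodules over rings such as $\Lambda$ in \cite{Abe}.

\begin{itemize}
\item[(S1)] Each $B_J$ is a summand of a product of the $B_i$. There are maps
$\eta_J:R\to B_J$ and $\mu_J:B_J\to R$ whose composite is the product
$\mathfrak d_J$ of the Vandermonde determinants of the blocks of $J$. If
$|i-j|>1$, then $B_{\{i,j\}}\simeq B_iB_j$ by $1\otimes1\mapsto1\otimes1\otimes1$.
If $|i-j|=1$, then $B_{\{i,j\}}\oplus B_i\simeq B_iB_jB_i$, by
$1\otimes1\mapsto1\otimes1\otimes1\otimes1$ on the first summand and by
$(1\otimes\eta_j\otimes1)\iota_i$ on the second.

\item[(S2)] The morphisms between products of the $B_i$ are generated, under
sum, composition and tensor product, by $R$, by the maps
$\mu_i,\eta_i,\iota_i,\pi_i$, and by the braid morphisms. The latter are the
projections onto $B_{\{i,j\}}$ given by (S1), followed by the inclusions with
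$i$ and $j$ exchanged. Every morphism is a sum of morphisms which factor
through the $B_{\underline w}$. Every endomorphism of $B_{\underline w}$ is the
sum of a left multiplication by an element of $R$ and of morphisms which factor
through the $B_{\underline y}$ with $y<w$.
\end{itemize}

Over the fraction field of $R$, an object $B$ of $\SC$ is a direct sum of
graphs of elements of $W$. Let $[B]\in\Zm[W]$ be the sum of these elements.
Then $[B_J]=\sum_{w\in W_J}w$. By (S2), the Krull--Schmidt category $\SC$ has
at most $|W|$ indecomposable objects. Since the $[B_{\underline w}]$ form a
basis of $\Zm[W]$, we get:
\begin{itemize}
\item[(S3)] $B\mapsto[B]$ identifies the split Grothendieck ring of $\SC$ with
$\Zm[W]$.
\end{itemize}

\begin{nota}
Put $C(\sigma_i)=(B_i\xrightarrow{\mu_i}R)$ and
$C(\sigma_i^{-1})=(R\xrightarrow{\eta_i}B_i)$, with $R$ in homological degree
$0$. For a braid word $\beta$, the Rouquier complex $C(\beta)$ is the tensor
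product of the complexes of its letters.
\end{nota}

\subsection{Twisted traces}\label{para-traces}

Let $r\in\{q,q^{-1}\}\subset\Zm_l^\times$; the choice is made in
\S\ref{para-hecke}. Let $\phi$ be the continuous automorphism
$x_i\mapsto x_i^r$ of $R$. It commutes with $W$, so it induces a semilinear
automorphism $\phi_X$ of each object $X$ of $\BC$. We also write $\phi$ for the
monoidal automorphism of $\BC$ which is the identity on objects and sends
$u:X\to X'$ to $\phi_{X'}u\phi_X^{-1}$.

\begin{defin}
A $\phi$-trace is a $\Lambda$-linear functor $S$ on $\BC$ with natural
isomorphisms $\tau_{X,Y}:S(XY)\to S(Y\,\phi X)$ such that $\tau_{R,Y}=\id$ and
$\tau_{XX',Y}=\tau_{X',Y\phi X}\circ\tau_{X,X'Y}$.
\end{defin}

We recall the twisted horizontal trace $\TC$, cf.\ \cite[\S3]{BPW}. It has the
same objects as $\BC$. The module $\TC(X,Y)$ is generated by classes $[u]$,
linear in $u$, of morphisms $u:X\,\phi Z\to ZY$. The relations are
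$[(g\otimes1)v]=[v(1\otimes\phi g)]$ for $g:Z'\to Z$ and
$v:X\,\phi Z\to Z'Y$. Taking $Z=R$ gives a functor $\BC\to\TC$, which is a
$\phi$-trace. Every $\phi$-trace $S$ extends to a functor on $\TC$, with $[u]$
acting by
\begin{equation}\label{eq-action}
S(X)\to S(ZZ^*X)\xrightarrow{\ \tau\ }S(Z^*X\,\phi Z)
\xrightarrow{\ u\ }S(Z^*ZY)\to S(Y).
\end{equation}

\begin{nota}
Put $E=\TC(R,R)$. It is generated by the classes $[u]$ of endomorphisms of
objects of $\BC$, with $[gv]=[v\,\phi(g)]$ and $[u'][u]=[u\otimes u']$.
\end{nota}

\subsection{The monodromic Hecke category}\label{para-hecke}

Let $(\HC,*)$ be the stable monoidal category of free monodromic unipotent
\'etale $\Lambda$-sheaves on $\bU\backslash GL_n/\bU$. See \cite{BY,BR1} for
field coefficients, and \cite{Et1}, \cite[\S2]{Et3} for integral coefficients.
Let $D$ be the Sylow $l$-subgroup of $\bT^F$. Let
$\epsilon\in\Lambda\Gamma$ be the idempotent which averages over the product of
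$\bU^F$ and the prime-to-$l$ part of $\bT^F$. We use $\HC$ only through the
following known properties.

\begin{itemize}
\item[(H1)] There are standard and costandard objects $\Delta_w$ and
$\nabla_w$. The unit is $\Delta_1=\nabla_1$, and its endomorphism ring is $R$.
The bimodule $\Hom(\Delta_y,\nabla_w[j])$ is the graph of $w$ if $y=w$ and
$j=0$, and vanishes otherwise. The tilting objects, those having both a
standard and a costandard filtration, form a monoidal subcategory. Its
indecomposable objects are the $T_w$. It is generated under convolution, sums
and summands by the $T_{s_i}$, and there are fibre sequences
\[
\Delta_{s_i}\to T_{s_i}\to\Delta_1,\qquad \Delta_1\to T_{s_i}\to\nabla_{s_i}.
\]
These structures are compatible with reduction modulo $\varpi$.

\item[(H2)] (\cite[\S\S9--11]{BR1}, \cite{BR2}.) With coefficients in $k$,
monodromy identifies $\End(T_{w_0})$ with $(R\otimes_{R^W}R)\otimes k$. The
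functor $\Hom(T_{w_0},-)$ from tilting objects to bimodules is fully faithful
and monoidal, and sends $T_{s_i}$ to $B_i\otimes k$.

\item[(H3)] (\cite{Et1,Et2}, \cite[\S2.2]{Et3}, \cite{Zhu}.) The functor $F_*$
is a monoidal autoequivalence of $\HC$ which preserves each $T_w$. It acts on
$R$ by $\phi$; this fixes $r$. The functor to the categorical trace of
Frobenius is an exact functor $\tr:\HC\to D(\Lambda\Gamma)$, with coherent
isomorphisms $\tr(X*Y)\simeq\tr(Y*F_*X)$. It sends tilting objects to finitely
generated projective modules in degree $0$. For a positive word $\beta$ with
image $w\in W$,
\[
\tr(\Delta_{s_{i_1}}*\cdots*\Delta_{s_{i_m}})\simeq
e\,R\Gamma_c(Y_\beta,\Lambda)[m],
\]
where $e$ averages over the prime-to-$l$ part of $\bT^{wF}$. In particular
$\tr(\Delta_1)=\Lambda\Gamma\epsilon$. On this module $R$ acts by right
translations, through the surjection $R\to\Lambda[D]$ given by the Lang
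covering of $\bT$.
\end{itemize}

We normalize the generator of monodromy so that $x_i$ maps to the diagonal
matrix with $\gamma$ in position $i$ and $1$ elsewhere. Thus
\begin{equation}\label{eq-D}
\Lambda[D]=R/(x_i^{l^\nu}-1)_i=R/(\phi(x_i)-x_i)_i.
\end{equation}

\rem The $\rho_O$ belong to Lusztig series of $l$-elements, hence to unipotent
blocks. By \cite[\S9]{BoR}, the complex $(1-e)R\Gamma_c(Y_\beta,\Lambda)$ has
no component in these blocks. So $e$ can be omitted after tensoring with any
lattice in $\bigoplus_O\rho_O$.

\section{About the Khovanov--Rozansky functor}

\subsection{Definition and first values}

Choose $h\in\Lambda[x]$ with $h'=f$ and put $\hh=\sum_ih(x_i)$. Since $f$ is
monic, $N+1$ is a unit in $\Lambda$. Each $R_0^J$ is a polynomial ring
$\Lambda[z_1,\dots,z_n]$, flat over $\Lambda[\hh]$. For an $R_0^J$-bimodule $X$
on which $\hh$ is central, consider the relative Hochschild homology
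\[
\KC_J(X)=\HH_n(R_0^J/\Lambda[\hh];X)\oplus\HH_{n+1}(R_0^J/\Lambda[\hh];X).
\]
Write $\hh(z)-\hh(z')=\sum_j(z_j-z'_j)g_j$. The standard resolution of the
diagonal over the hypersurface $\hh(z)=\hh(z')$ is $2$-periodic from degree
$n-1$ on. It identifies $\KC_J(X)$ with the homology of the $\Zm/2$-graded
complex
\begin{equation}\label{eq-MF}
X\otimes\textstyle\bigwedge(\theta_1,\dots,\theta_n),\qquad
\sum_j\bigl((z_j-z'_j)\,\partial/\partial\theta_j+g_j\theta_j\bigr).
\end{equation}
Let $X$ be an $(R_0^I,R_0^J)$-bimodule and $Y$ an $(R_0^J,R_0^I)$-bimodule,
both projective on each side and with $\hh$ central. The cyclic invariance of
Hochschild homology, cf.\ \cite{PS}, gives natural and coherent isomorphisms
\begin{equation}\label{eq-cyc}
\KC_I(X\otimes_{R_0^J}Y)\simeq\KC_J(Y\otimes_{R_0^I}X).
\end{equation}

\begin{defin}\label{def-KR}
Let $\KC$ be the functor $\KC_\emptyset$ on $\BC_0$. We denote by
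$\KR_f(\beta)$ the complex obtained by applying $\KC$ to each term of
$C(\beta)$. Let $\KC^0$ be the analogous functor over $k$, for the potential
$(x-1)^{N+1}/(N+1)$. The $\mathfrak{sl}_N$ homology over $k$ of the closure of
$\beta$ is the homology of $\KC^0(C(\beta))$.
\end{defin}

\rem In view of \eqref{eq-MF}, this is the construction of \cite{KR} written in
terms of Soergel bimodules, cf.\ \cite{Bec,Ra}. Conventions in the literature
differ by taking the mirror image.

\begin{lemma}\label{lem-values}
Let $Y\in\BC_0$.
\begin{enumerate}
\item $\KC(Y)$ is killed by the $f(x_i)$, and so is finite over $\Lambda$.
\item $\KC(B_iY)$ is killed by $\partial_if(x_i)$, acting on the factor $B_i$.
\item $\KC(B_J)$ is free over $\Lambda$ of rank
$r_J=\prod_jN(N-1)\cdots(N-n_j+1)$. Moreover $\KC(R_0)$ is
\[
L:=R_0/(f(x_1),\dots,f(x_n)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On \eqref{eq-MF}, both $z_j-z'_j$ and $g_j$ are null-homotopic. So $\KC_J(X)$
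is killed by the ideal $I_J$ generated by the $\partial\hh/\partial z_j$.

Consider a block of $J$ of size $a$, and write
$P(t)=\prod(t-x_i)=t^a+z_1t^{a-1}+\dots+z_a$, the product being taken over this
block. Then
\[
\frac{\partial\hh}{\partial z_j}=-\sum_i\frac{f(x_i)\,x_i^{a-j}}{P'(x_i)}.
\]
The residue pairing on polynomials modulo $P$ is perfect. So these elements
generate the same ideal as the coefficients of the remainder of $f$ modulo $P$.
For $a=1$ this gives (1). For $a=2$, one of these coefficients is
$\partial_if(x_i)$, and (2) follows from $\KC(B_iY)\simeq\KC_{\{i\}}(Y)$.

In general $R_0^J/I_J$ parametrizes the families of monic divisors of $f$ of
degrees $n_j$. It is therefore free of rank $\prod_j\binom N{n_j}$ over
$\Lambda$. Hence the partial derivatives form a locally regular sequence, and
$\KC_J(R_0^J)=R_0^J/I_J$. By \eqref{eq-cyc} we have
$\KC(B_J)\simeq\KC_J(R_0)$, which is a sum of $|W_J|$ copies of this module.
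\end{proof}

Since $f\equiv(x-1)^N$ modulo $\varpi$, the elements $x_i-1$ act topologically
nilpotently on $\KC(Y)$. So $\KC$ and the isomorphisms \eqref{eq-cyc} extend
from $\BC_0$ to $\BC$. From now on we view $\KC$ as a functor on $\BC$.

\subsection{Invariance under Frobenius}

Put $v_i=\partial_i(\phi(x_i))$. It is a unit of $R^{\{i\}}$, since its
constant term is $r$.

\begin{prop}\label{prop-twist}
The isomorphisms \eqref{eq-cyc} make $\KC$ a $\phi$-trace.
\end{prop}

\begin{proof}
Call a morphism $u$ negligible if $\KC(u\otimes\id_Y)=0$ for all $Y$. By
\eqref{eq-cyc}, the negligible morphisms form a two-sided tensor ideal. Since
$\phi$ is the identity on objects, only naturality has to be checked. It
amounts to saying that $\phi(u)-u$ is negligible for every $u$.

The morphisms with this property are stable under sum, composition, tensor
product and inversion. Let $B$ be the product of the $B_i$ along a reduced word
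for the longest element of $W_J$. The split inclusion $B_J\to B$ of (S1) sends
$1\otimes1$ to $1\otimes\dots\otimes1$, so it is fixed by $\phi$. We may
therefore restrict to products of the $B_i$. By (S2), it is enough to treat the
generators.

The series $x^r-x$ vanishes on $\Sigma$. By Weierstrass division,
$x^r-x=f(x)g(x)$ for some $g\in\Lambda[[x-1]]$. So for $a\in R$, the element
$\phi(a)-a$ lies in the ideal generated by the $f(x_i)$. It is negligible by
Lemma \ref{lem-values}(1). Moreover
\[
v_i-1=\partial_i\bigl(f(x_i)g(x_i)\bigr)\in\bigl(f(x_i),\,\partial_if(x_i)\bigr),
\]
so $v_i-1$ is a negligible endomorphism of $B_i$ by Lemma \ref{lem-values}(2).
The formulas
\[
\phi(\mu_i)=\mu_i,\qquad\phi(\iota_i)=\iota_i,\qquad
\phi(\eta_i)=v_i\eta_i,\qquad\phi(\pi_i)=v_i^{-1}\pi_i
\]
settle these four generators. Finally the inclusions of $B_{\{i,j\}}$ in (S1)
are fixed by $\phi$. So the isomorphisms of (S1) have the required property,
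hence also their inverses, hence the braid morphisms.
\end{proof}

In particular $L=\KC(R)$ is an $E$-module. We now describe $E$ and this module.

\begin{lemma}\label{lem-E}
Put $c_i=[\id_{B_i}]$ and $b_i=c_i-1$.
\begin{enumerate}
\item The map $R\to E$ factors through $\Lambda[D]$, and $E$ is generated by
$|W|\,|D|$ elements as a $\Lambda$-module.
\item $b_i$ is invertible, and $b_ia=s_i(a)b_i$ for all $a\in\Lambda[D]$.
\item $b_i$ acts on $L$ by $a\mapsto-s_i(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $a\in R$ we have $[a]=[\phi(a)]$, so the first claim follows from
\eqref{eq-D}. If an endomorphism factors through $Z'$, its class is the class
of an endomorphism of $Z'$. By (S2) and induction on $w$, we obtain
$E=\sum_w[\id_{B_{\underline w}}]\,\Lambda[D]$.

(2) On $B_i$ we have $a\otimes1-1\otimes s_i(a)=\partial_i(a)\,\eta_i\mu_i$.
Taking classes gives
\[
c_ia-s_i(a)c_i=\bigl[\mu_i\,\phi(\partial_i(a)\eta_i)\bigr]=a-s_i(a),
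\]
which is the commutation rule.

Let $\iota'_i:B_i\to B_iB_i$ insert $x_i$ in the middle factor. Since $(1,x_i)$
is a basis of $R$ over $R^{\{i\}}$, we can write
$\id_{B_iB_i}=\iota_ip+\iota'_i\pi_i$ with $p\iota_i=\id$. Hence
\[
c_i^2=[p\,\phi(\iota_i)]+[\pi_i\,\phi(\iota'_i)]=(1+v_i)c_i.
\]
This reads $b_i(b_i+1-v_i)=v_i$. Since $v_i$ is a unit commuting with $b_i$,
the element $b_i$ is invertible.

(3) The operator $c_i$ on $L$ is the composite \eqref{eq-action}, in which
$\tau$ is the ordinary cyclic isomorphism. The same composite is defined on
absolute Hochschild homology. It is compatible with the map
\[
\Omega^n=\HH_n(R_0/\Lambda)\longrightarrow
\HH_n(R_0/\Lambda[\hh])=\Omega^n/d\hh\wedge\Omega^{n-1}=L,
\]
which is surjective. On $\Omega^n$ it is the endomorphism of Hochschild
homology induced by the bimodule $B_i$. As $\Omega^n$ is torsion-free, we may
compute it after inverting $(x_i-x_{i+1})^2$. Then $B_i$ is the sum of the
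graphs of $1$ and $s_i$, so the endomorphism is $1+s_i^*$. It sends
$a\,dx_1\cdots dx_n$ to $(a-s_ia)\,dx_1\cdots dx_n$.
\end{proof}

\subsection{Recovering the functor from the unit object}

\begin{lemma}\label{lem-detect}
Let $S$ be a linear functor from $\TC$ to finite-dimensional vector spaces over
$k$ or $K$. Then the function $B\mapsto\dim S(B)$ is determined by its values
on the $B_J$. In particular, if $S(B_J)=0$ for all $J$, then $S=0$.
\end{lemma}

\begin{proof}
The functor $S$ extends to $\SC$, so by (S3) it defines a linear form on
$\Zm[W]$. Since $S(XY)\simeq S(YX)$ for $X,Y\in\BC$, this form is a class
function. Its value on $[B_J]$ is $|W_J|$ times its scalar product with the
permutation character of $W/W_J$. These characters span the class functions on
$\mathfrak S_n$.
\end{proof}

For an $E$-module $V$, define two functors on $\TC$ by
\[
j_!V(B)=\TC(R,B)\otimes_EV,\qquad j_*V(B)=\Hom_E(\TC(B,R),V).
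\]
For any linear functor $S$ on $\TC$ with $S(R)=V$ there are natural maps
$j_!V\to S\to j_*V$. Their composite depends only on $V$.

\begin{prop}\label{prop-gen}
The map $j_!L\to\KC$ is surjective, and $\KC\otimes k\to j_*(L\otimes k)$ is
injective. The map $\KC\to j_*L$ is injective with torsion-free cokernel. In
particular the values of $\KC$ are free.
\end{prop}

\begin{proof}
Put $y_i=x_i-1$, so that $L\otimes k=k[y_1,\dots,y_n]/(y_i^N)_i$. The composite
\[
L\otimes k\xrightarrow{\ \eta_J\ }\KC(B_J)\otimes k
\xrightarrow{\ \mu_J\ }L\otimes k
\]
is multiplication by $\mathfrak d_J$. For a block of size $a\leq N$, the
lexicographic leading monomial of the Vandermonde determinant is
$y_1^{a-1}y_2^{a-2}\cdots y_{a-1}$. Multiply the determinant by the monomials
$\prod y_i^{e_i}$ with $0\leq e_i<N-a+i$. The products have distinct nonzero
leading monomials, and there are $N(N-1)\cdots(N-a+1)$ of them.

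So the composite has rank at least $r_J$. By Lemma \ref{lem-values}(3), this is
the dimension of the middle term. Hence the first map is surjective and the
second is injective. It follows that the cokernel of $j_!L\to\KC\otimes k$ and
the kernel of $\KC\otimes k\to j_*(L\otimes k)$ vanish on every $B_J$. They are
zero by Lemma \ref{lem-detect}. With Nakayama's lemma, this proves the first
sentence.

The injection just obtained factors through $(j_*L)\otimes k$. So
$\KC\to j_*L$ is injective modulo $\varpi$. The values of $\KC$ are finitely
generated and those of $j_*L$ are torsion-free, which gives the rest.
\end{proof}

\begin{corol}\label{cor-rigid}
Let $S$ be a $\phi$-trace with values in finite free $\Lambda$-modules. Suppose
that $S(R)\simeq L$ as an $E$-module, and that $S(B_J)$ has rank $r_J$ for all
$J$. Then $S\simeq\KC$ as functors.
\end{corol}

\begin{proof}
By Lemma \ref{lem-detect}, $S(B)$ and $\KC(B)$ have the same rank for every
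$B$. The image of $S(B)\to j_*L(B)$ contains the image of $j_!L(B)$, which is
$\KC(B)$. So this map is injective, and its image contains $\KC(B)$ with finite
index. Since $j_*L(B)/\KC(B)$ is torsion-free, the image is $\KC(B)$.
\end{proof}

The reduction of $h$ modulo $\varpi$ may differ from $(x-1)^{N+1}/(N+1)$ by a
nonconstant polynomial in $x^l$. This has no effect on the functor.

\begin{corol}\label{cor-modl}
We have $\KC\otimes k\simeq\KC^0$. Hence $\KR_f(\beta)\otimes k$ computes the
$\mathfrak{sl}_N$ homology over $k$.
\end{corol}

\begin{proof}
In $k[[x-1]]$, the series $x^r-x$ is divisible by $(x-1)^N$. So the proofs of
\ref{lem-values}, \ref{prop-twist}, \ref{lem-E}(3) and of the first sentence of
\ref{prop-gen} apply to $\KC^0$, with $k$ and $(x-1)^N$ in place of $\Lambda$
and $f$. The elements $b_i$ and $\Lambda[D]$ generate the algebra $E$, so
$\KC^0(R)=L\otimes k$ as an $E$-module. Both functors are therefore the image
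of $j_!(L\otimes k)\to j_*(L\otimes k)$.
\end{proof}

\section{The unit object determines the cohomology}

It remains to produce, from Deligne--Lusztig theory, a $\phi$-trace which
satisfies the hypotheses of Corollary \ref{cor-rigid}. We proceed as follows.

(a) In \S\ref{para-soergel} we lift (H2) to $\Lambda$, compatibly with
Frobenius. This turns $\tr$ into a $\phi$-trace $Q$ on $\BC$.

(b) In \S\ref{para-lattice} we identify $E$ with the Yokonuma--Hecke algebra
$\End_\Gamma(\Lambda\Gamma\epsilon)$. The $E$-module $L$ then generates the
lattice $M$.

(c) In \S\ref{para-proof} we compare $M\otimes_{\Lambda\Gamma}Q$ with $\KC$.

(d) In \S\ref{para-torsion} we deduce the statements about torsion.

\subsection{Integral Soergel theory and Frobenius}\label{para-soergel}

Let $A_t$ be the tensor product of $t$ copies of $R$ over $R^W$.

\begin{lemma}\label{lem-amitsur}
The Amitsur complex $A_1^\times\to A_2^\times\to A_3^\times\to\cdots$ is exact
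at $A_t^\times$ for all $t\geq2$.
\end{lemma}

\begin{proof}
The rings $R^W$ and $A_t$ are complete and local, with finite residue field
$k$. By \cite[Theorem 11.7]{Gr}, their higher flat cohomology with values in
$\mathbb G_m$ is that of $k$, and so vanishes. Hence the \v Cech complex of the
finite flat covering $R^W\to R$ computes the cohomology of $R^W$, and is exact
in positive degrees.
\end{proof}

\begin{prop}\label{prop-soergel}
Put $\Xi=T_{w_0}$. The functor $\Vm=\Hom(\Xi,-)$ can be made into a monoidal
equivalence from the tilting objects of $\HC$ to $\SC$. It sends $T_{s_i}$ to
$B_i$, and there is a monoidal isomorphism $\Vm F_*\simeq\phi\Vm$.
\end{prop}

\begin{proof}
Let $T$ and $T'$ be tilting. By (H1), $\Hom(T,T')$ is finite free over $R$, and
its formation commutes with reduction modulo $\varpi$. Over the fraction field
of $R$, it is a direct sum of graphs of elements of $W$ which occur in both $T$
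and $T'$. So $R\otimes R$ acts on it through $A_2$, and through $B_i$ if
$T'=T_{s_i}$. By (H2) and Nakayama's lemma,
\[
\End(\Xi)=A_2,\qquad\Vm(T_{s_i})\simeq B_i,\qquad\Vm(\Delta_1)\simeq R.
\]
Next consider
\[
\Hom(T,T')\otimes k\to\Hom_{A_2}(\Vm T,\Vm T')\otimes k
\to\Hom_{A_2}(\Vm T\otimes k,\Vm T'\otimes k).
\]
The second map is injective and the composite is bijective. So the first map is
bijective, and $\Vm$ is fully faithful.

Over $k$, naturality shows that the monoidal structure of (H2) has the form
$u\otimes u'\mapsto(u*u')\bar\kappa$ for some $\bar\kappa:\Xi\to\Xi*\Xi$. Lift
$\bar\kappa$ to a morphism $\kappa$ over $\Lambda$. The same formula gives
natural maps
\[
\Vm T\otimes_R\Vm T'\longrightarrow\Vm(T*T'),
\]
which are isomorphisms by Nakayama's lemma. In particular $\Vm(\Xi*\Xi*\Xi)$ is
free of rank one over $A_4$, and both $(\kappa*1)\kappa$ and $(1*\kappa)\kappa$
generate it. Their ratio is an element of $A_4^\times$, and the pentagon axiom
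says that it is a cocycle. Multiplying $\kappa$ by an element of $A_3^\times$
changes it by the corresponding coboundary. By Lemma \ref{lem-amitsur} we may
assume that the ratio is $1$. Then $\Vm$ is monoidal, and its essential image
is $\SC$ by (H1) and (S1).

Finally, an isomorphism $F_*\Xi\simeq\Xi$ gives natural $\phi$-semilinear
bijections $\Vm T\to\Vm F_*T$, that is, an isomorphism $\phi\Vm\simeq\Vm F_*$.
It is monoidal if the chosen isomorphism carries $F_*\kappa$ to $\kappa$. Both
morphisms generate the $A_3$-module $\Vm(\Xi*\Xi)$ and both are coassociative,
so their ratio is a cocycle in $A_3^\times$. By Lemma \ref{lem-amitsur}, we can
make it $1$ by changing the isomorphism by an element of $A_2^\times$.
\end{proof}

\begin{nota}
Put $Q=\tr\circ\Vm^{-1}$. It is a $\phi$-trace with values in finitely
generated projective $\Lambda\Gamma$-modules, and $Q(R)=\Lambda\Gamma\epsilon$.
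For any braid word $\beta$, let $\Delta_\beta$ be the convolution of the
objects $\Delta_{s_i}[1]$ for its letters $\sigma_i$ and $\nabla_{s_i}[-1]$ for
its letters $\sigma_i^{-1}$.
\end{nota}

\begin{lemma}\label{lem-cube}
We have $\tr(\Delta_\beta)\simeq Q(C(\beta))$. For $\beta$ positive of length
$m$, this complex is $e\,R\Gamma_c(Y_\beta,\Lambda)[2m]$.
\end{lemma}

\begin{proof}
By (H1), the maps $T_{s_i}\to\Delta_1$ and $\Delta_1\to T_{s_i}$ generate their
modules of morphisms over $R$. So $\Vm$ sends them to $\mu_i$ and $\eta_i$, up
to units. The object $\Delta_{s_i}[1]$ is the cofibre of the first, and
$\nabla_{s_i}[-1]$ is the fibre of the second. Convolving these maps gives a
cube of tilting objects whose totalization is $\Delta_\beta$. The exact functor
$\tr$ sends it to a cube with all its vertices in degree $0$. This is a cube of
modules, and its totalization is the complex $Q(C(\beta))$. The last assertion
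is part of (H3).
\end{proof}

\subsection{Construction of the lattice}\label{para-lattice}

Put $H=\End_\Gamma(\Lambda\Gamma\epsilon)$. By the Bruhat decomposition,
$H=\bigoplus_{w\in W}\Lambda[D]\,t_w$, where $t_wa=w(a)t_w$ for
$a\in\Lambda[D]$. Let $\mm$ be the maximal ideal of the local ring
$\Lambda[D]$. Then $\mm H$ is a two-sided ideal.

\begin{prop}\label{prop-EH}
The map $E\to H$ defined by $Q$ is an isomorphism. For any choice of reduced
words, the corresponding products $b_w$ of the $b_i$ form a basis of $E$ over
$\Lambda[D]$.
\end{prop}

\begin{proof}
Write the image of $b_w$ as $\sum_ya_yt_y$. By Lemma \ref{lem-E}(2), we have
$a_y\,(y(z)-w(z))=0$ for all $z\in D$. The group $W$ acts faithfully on $D$, so
$a_y\in\mm$ for $y\neq w$. Since $b_w$ is invertible, $a_w\notin\mm$. By
Nakayama's lemma, the images of the $b_w$ form a basis of $H$. So $E\to H$ is
surjective. Now $H$ is free of rank $|W|\,|D|$ over $\Lambda$, and Lemma
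\ref{lem-E}(1) shows that the map is bijective.
\end{proof}

For an orbit $O\subset\Sigma^n$ put $S_O=\rho_O\otimes_{\Lambda\Gamma}Q$. We
view each $\theta\in\Sigma^n$ as a character of $D$. By the Mackey formula,
$S_O(R)=\rho_O\epsilon$ is a sum of eigenlines for $D$, one for each
$\theta\in O$. Likewise $L\otimes K$ is a sum of eigenlines, one for each
$\theta\in\Sigma^n$.

\begin{lemma}\label{lem-ranks}
The dimension of $S_O(B_J)$ is the number of $\theta\in O$ whose stabilizer in
$W_J$ is trivial. In particular $\sum_O\dim S_O(B_J)=r_J$.
\end{lemma}

\begin{proof}
View $\dim S_O$ as a linear form on $\Zm[W]$. If $\beta$ is a reduced word for
$w$, the class of $C(\beta)$ is $\prod_j(1-[B_{i_j}])=\sgn(w)\,w$. By Lemma
\ref{lem-cube}, the value of our form on $\sgn(w)\,w$ is the sum of the
multiplicities of the dual of $\rho_O$ in the Deligne--Lusztig characters
attached to the characters of $\bT^{wF}$.

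The character $\rho_O$ is the semisimple character of its Lusztig series, and
the centralizer attached to this series is split. By \cite[\S10]{DL}, its
multiplicity is $1$ in every Deligne--Lusztig character of the series. The
characters of $\bT^{wF}$ which belong to this series correspond to the
$w$-fixed elements of $O$. The same holds for the dual. Therefore
\[
\dim S_O(B_J)=\sum_{\theta\in O}\ \sum_{w\in W_J,\ w\theta=\theta}\sgn(w).
\]
Stabilizers are generated by transpositions. So the inner sum is $1$ if the
stabilizer is trivial, and $0$ otherwise.
\end{proof}

\begin{lemma}\label{lem-rational}
There is an isomorphism of $E$-modules
$L\otimes K\simeq\bigoplus_O\rho_O\epsilon$.
\end{lemma}

\begin{proof}
We first show that $b_i=-1$ on the $\theta$-eigenline of $\rho_O\epsilon$
whenever $s_i\theta=\theta$. Since $\mu_i\eta_i=x_i-x_{i+1}$, the image of
$S_O(\mu_i)$ contains every eigenline whose character is not fixed by $s_i$. By
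Lemma \ref{lem-ranks} for $J=\{i\}$, it is exactly their sum. By
\eqref{eq-action}, the operator $c_i$ factors through the evaluation
$\mu_i\pi_i$, so its image lies in this sum. On the other hand $c_i=1+b_i$
preserves the $\theta$-eigenline. Hence $c_i$ kills it, as claimed. By Lemma
\ref{lem-E}(3), the same property holds in $L\otimes K$.

Now choose $\theta\in O$ whose equal entries are consecutive. Its stabilizer is
generated by simple transpositions. Let $V_\theta$ be the $E\otimes K$-module
generated by one vector, subject to the relations that $D$ acts on it by
$\theta$ and that $b_i$ acts on it by $-1$ whenever $s_i\theta=\theta$. By
Proposition \ref{prop-EH}, $\dim V_\theta\leq|O|$.

The invertible elements $b_w$ permute transitively the eigenlines indexed by
$O$. So $V_\theta$ surjects onto $\rho_O\epsilon$, and also onto the part of
$L\otimes K$ indexed by $O$. Both have dimension $|O|$, so both are isomorphic
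to $V_\theta$.
\end{proof}

\begin{defin}
Use Lemma \ref{lem-rational} to view $L$ as a lattice in
$\bigoplus_O\rho_O\epsilon$. We put
$M=L\cdot\Lambda\Gamma\subset\bigoplus_O\rho_O$.
\end{defin}

This is a stable lattice. By Proposition \ref{prop-EH}, $L$ is stable under
$\epsilon\Lambda\Gamma\epsilon$. Hence $M\epsilon=L$.

\begin{lemma}\label{lem-proj}
If $l>n$ and $\Sigma=\mu_{l^\nu}$, then $M$ is the projective cover of the
trivial module.
\end{lemma}

\begin{proof}
Here $L$ is free of rank one over $\Lambda[D]$. Take for the $t_w$ the double
cosets of the permutation matrices. They satisfy the braid relations, and
$t_{s_i}^2=q+a_it_{s_i}$, where $a_i\in\Lambda[D]$ has augmentation $q-1$. So
$H/\mm H\simeq k[W]$, which is semisimple.

Let $P$ be the projective cover of the one-dimensional $H$-module $L/\mm L$. It
is free over $\Lambda[D]$, and $P/\mm P=L/\mm L$ by semisimplicity. So $P$ has
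rank one, and the surjection $P\to L$ is bijective. Thus
$L\simeq\varepsilon\Lambda\Gamma\epsilon$ for a primitive idempotent
$\varepsilon\in\epsilon\Lambda\Gamma\epsilon$.

We obtain a surjection $\varepsilon\Lambda\Gamma\to M$ whose kernel is killed
by $\epsilon$. No irreducible constituent of $\epsilon K\Gamma$ is killed by
$\epsilon$, so the kernel is zero. Hence $M$ is projective and indecomposable.
The trivial representation is one of the $\rho_O$, so $M$ has the trivial
module as a quotient.
\end{proof}

\subsection{The comparison}\label{para-proof}

\begin{thm}\label{thm-all}
The functors $M\otimes_{\Lambda\Gamma}Q$ and $\KC$ are isomorphic. For every
braid word $\beta$, positive or not,
\[
M\otimes^L_{\Lambda\Gamma}\tr(\Delta_\beta)\simeq\KR_f(\beta).
\]
\end{thm}

\begin{proof}
The functor $S=M\otimes_{\Lambda\Gamma}Q$ is a $\phi$-trace. Its values are
free over $\Lambda$, because those of $Q$ are projective. We have
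$S(R)=M\epsilon=L$ as $E$-modules, and $S(B_J)$ has rank $r_J$ by Lemma
\ref{lem-ranks}. So $S\simeq\KC$ by Corollary \ref{cor-rigid}. Apply this
isomorphism to $C(\beta)$ and use Lemma \ref{lem-cube}.
\end{proof}

Theorem A now follows from Lemmas \ref{lem-cube} and \ref{lem-proj}, together
with the remark at the end of \S\ref{para-hecke}.

\begin{proof}[Proof of Corollary B]
Let $\widetilde Y$ be the variety of triples $(g,z,u)$ such that
$g^{-1}F(g)=\mathrm{br}_\beta(z,u)$. It is the pullback of the Lang covering to
$\Am^m\times\bU$. Therefore
\[
R\Gamma_c(\Am^m\times\bU,\mathrm{br}_\beta^*\MC)\simeq
M\otimes^L_{\Lambda\Gamma}R\Gamma_c(\widetilde Y,\Lambda).
\]
The map $z\mapsto u_i(z)\dot s_i\bU$ identifies $\Am^1$ with
$\bU\dot s_i\bU/\bU$. So the formula
$g_j=g\,u_{i_1}(z_1)\dot s_{i_1}\cdots u_{i_j}(z_j)\dot s_{i_j}$ makes
$\widetilde Y$ a $\Gamma$-equivariant $\bU$-torsor over $Y_\beta$, namely the
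torsor of representatives of $g_0\bU$. Hence
$R\Gamma_c(\widetilde Y,\Lambda)[2\delta]\simeq R\Gamma_c(Y_\beta,\Lambda)[2m]$.
We conclude by Theorem A and Corollary \ref{cor-modl}.
\end{proof}

\subsection{Torsion and roots of the full twist}\label{para-torsion}

We now suppose that $l>n$, $N=l^\nu$ and $f=x^N-1$. By Gornik's theorem
\cite{Go}, the space $H_j(\KR_f(\beta))\otimes K$ has a basis indexed by the
colourings of the components of the closure of $\beta$, by $N$ colours, for
which exactly $j$ crossings involve two different colours. The total rank is
thus $N^c$. Each nonzero cyclic torsion summand of the homology contributes $2$
to the dimension of the homology over $k$. With Theorem A and Corollary
\ref{cor-modl}, this proves Theorem C(1).

For Theorem C(2) we need a computation in rank one.

\begin{lemma}\label{lem-sl2}
The surface
$Y^\circ=\{(u,v)\in\Am^2\times\Am^2:\ u\wedge v=v\wedge F(u)=1\}$ is
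connected, and $H^1(Y^\circ,\Fm_l)=0$.
\end{lemma}

\begin{proof}
This is the variety $Y_{\sigma^2}$ for $SL_2$, so it is smooth of pure
dimension $2$. On it we have $F(u)=-u+av$, where $a=u\wedge F(u)$. Up to a
scalar, $a$ is the product of $q+1$ linear forms $\lambda(u)$, which define the
rational lines of $\Am^2$.

The open set $a\neq0$ is mapped isomorphically by $u$ onto the complement of
these lines. The locus $a=0$ is a finite union of affine lines, one for each
$u\neq0$ with $F(u)=-u$. So the open set is dense, and $Y^\circ$ is connected.

The first cohomology group of the open set is spanned by the Kummer classes of
the forms $\lambda$. Where $a=0$, differentiating the equations gives
$du=v\,da$ and $u\wedge dv=0$. Since the cotangent space has dimension $2$, we
get $da\neq0$. Every rational line contains some $u\neq0$ with $F(u)=-u$. So
for each $\lambda$ there is a curve along which $\lambda$ vanishes to order one
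and the other forms do not vanish. Hence no nonzero class extends to $Y^\circ$.
\end{proof}

\begin{prop}\label{prop-H2}
If some generator $\sigma_i$ occurs at least twice in the positive word
$\beta$, then $H_2(\KR_f(\beta))\neq0$.
\end{prop}

\begin{proof}
Put $C=Q(C(\beta))$ and $C'=Q(C(\sigma_i^2))$. Since $R$ is a subcomplex of
each $C(\sigma_j)$, the two occurrences of $\sigma_i$ give a map $C'\to C$. It
is the identity in degree $0$.

Apply Theorem \ref{thm-all} to the set $\{1\}$ in place of $\Sigma$, which is
allowed because $l$ is odd. The corresponding lattice is the trivial module. By
Lemma \ref{lem-values}(2), the corresponding functor kills every nonempty
product of the $B_j$. After extension of scalars we get
\begin{equation}\label{eq-acyclic}
\Lambda\otimes_{\Lambda\Gamma}C\simeq\Lambda .
\end{equation}

Let $\mathbf V$ be the unipotent radical of the minimal parabolic subgroup
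attached to $s_i$. The variety $Y_{\sigma_i^2}$ is a disjoint union of copies
of $Y^\circ$, indexed by $\Gamma/\mathbf V^FSL_2(\Fm_q)$. By Lemma
\ref{lem-cube}, Lemma \ref{lem-sl2} and Poincar\'e duality,
\[
H_1(C')=0,\qquad H_0(C')=\Lambda[\Gamma/\Gamma'],
\]
for a subgroup $\Gamma'$ containing the $i$-th copy of $SL_2(\Fm_q)$. The
composite $H_0(C')\to H_0(C)\to\Lambda$ given by \eqref{eq-acyclic} is
surjective. So it is a unit multiple of the augmentation.

Let $Z\subset\Gamma'$ be the diagonal subgroup of order $l$ of this
$SL_2(\Fm_q)$. Since $l>n$, the group $D$ is an abelian Sylow $l$-subgroup of
$\Gamma$. So $H^4(\Gamma,\Zm_l)=H^4(D,\Zm_l)^W$. Let $\xi_1,\dots,\xi_n$ be the
coordinate classes in $H^2(D,\Zm_l)$. The invariant class $\sum_j\xi_j^2$
restricts to twice a generator of $H^4(Z,\Zm_l)$, which is nonzero. By duality,
$H_3(Z,\Lambda)\to H_3(\Gamma,\Lambda)$ is nonzero. Hence there is a class
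\[
z'\in H_3(\Gamma',\Lambda)=H_3(\Gamma,H_0(C'))
\]
whose image $z$ in $H_3(\Gamma,H_0(C))$ is nonzero.

Consider the spectral sequence
\[
E^2_{a,b}=H_a(\Gamma,H_b(C))\Longrightarrow
H_{a+b}(\Lambda\otimes_{\Lambda\Gamma}C),
\]
and its analogue for $C'$. We have $d^2z'=0$ because $H_1(C')=0$, and so
$d^2z=0$. The class $z$ lies on the bottom row, so it is not a boundary. By
\eqref{eq-acyclic} it cannot survive. Therefore $d^3z\neq0$ in $E^3_{0,2}$, and
$\Lambda\otimes_{\Lambda\Gamma}H_2(C)\neq0$. By Lemma \ref{lem-proj}, this
module is a quotient of $M\otimes_{\Lambda\Gamma}H_2(C)=H_2(\KR_f(\beta))$.
\end{proof}

\begin{proof}[Proof of Theorem C(2)]
The length of $\beta$ is $m=n(n-1)/d>n-1$. So some generator occurs twice, and
$H_2(\KR_f(\beta))\neq0$ by Proposition \ref{prop-H2}.

A constant colouring of the closure of $\beta$ has no crossing involving two
colours. A nonconstant colouring gives at least $n-1$ pairs of strands of
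different colours. Any two strands cross exactly twice in the positive word
$\beta^d$, since it represents the full twist. So at least $2(n-1)/d>2$
crossings of $\beta$ involve two colours. By Gornik's theorem,
$H_2(\KR_f(\beta))\otimes K=0$.

By Theorem A, $\varepsilon H_c^{2m-2}(Y_\beta,\Lambda)$ is therefore a nonzero
torsion module. This says that the trivial module is a composition factor of
the torsion submodule of $H_c^{2m-2}(Y_\beta,\Lambda)$. The same then holds
over $\Zm_l$.
\end{proof}

\end{document}
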